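\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{Theorem}[definition]{Theorem}
\newtheorem{Proposition}[definition]{Proposition}
\newtheorem{Lemma}[definition]{Lemma}
\newtheorem{Corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\setlist[enumerate,1]{label=(\roman*),leftmargin=2.5em}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\BB}{\mathbb B}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\loc}{\mathrm{loc}}
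\newcommand{\av}{\operatorname{av}}

\title{The singularity theorems fail for continuous Lorentzian metrics with square integrable connection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the singularity theorems of Hawking, of Penrose, and of Hawking and Penrose do not extend to continuous Lorentzian metrics with locally square integrable Christoffel symbols, and hence not to the Geroch--Traschen class. In every dimension $n\ge4$ we construct a globally hyperbolic vacuum spacetime of this regularity in which a collapsing Kasner universe bounces and then expands forever. The example comes from a density theorem that has no curvature hypothesis: every Lorentzian metric is a uniform limit of distributional solutions of the vacuum Einstein equations. The main tool is a family of almost isometric diffeomorphisms whose differentials are large null rotations. It allows us to construct particles of positive or negative mass whose Ricci curvature is much smaller in $L^1$ than their far field indicates.

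\vskip 1em
\noindent\emph{Keywords:} Singularity theorems, low regularity, Geroch--Traschen metrics, weak solutions of the Einstein equations, convex integration

\medskip
\noindent\emph{MSC2020:} 83C75, 83C05, 53B30, 35D30
\end{abstract}

\section{Introduction}\label{sec:intro}

The theorems of Penrose \cite{P65}, Hawking \cite{H67}, and Hawking and Penrose \cite{HP} deduce the incompleteness of a spacetime from an energy condition, a causality condition, and an initial condition that expresses collapse. Their classical proofs need a $C^2$-metric. This leaves a way out, which was examined in \cite[Sec.\ 8.4]{HE}: collapse might lead to a region where the metric is rough but still solves the field equations weakly, and spacetime might continue beyond it. The natural setting for this question is the class of Geroch and Traschen \cite{GT,LM}, which consists of the locally uniformly non-degenerate metrics in $L^\infty_\loc\cap H^1_\loc$. For these the curvature is a well-defined distribution that is stable under approximation. The continuous members of the class are the metrics that appear in Christodoulou's formulation of strong cosmic censorship \cite{Chr}.

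\medskip

This way out has been closed in a sequence of ever larger regularity classes. All three theorems hold for $C^{1,1}$-metrics \cite{KSSV,KSV,GGKS}. Graf \cite{G20} proved those of Hawking and of Penrose for $C^1$-metrics. Kunzinger, Ohanyan, Schinnerl and Steinbauer \cite{KOSS} did the same for the Hawking--Penrose theorem, assuming that causal maximisers do not branch. Hawking's theorem has since been obtained for Lipschitz metrics \cite{CGHKS}, for which there is now a comparison theory \cite{BS}, and for $W^{1,p}$-metrics with Riemann tensor in $L^p$, $p>2n$ \cite{KRSV}. There are also versions under synthetic energy conditions, see \cite{CM,CMM}.

Metrics with connection in $L^2$ are named as a goal of this programme in \cite[Sec.\ 1]{KOSS}, and the question whether the theorems persist down to the Geroch--Traschen class is posed in \cite[Sec.\ 1]{KRSV}. The Riemannian analogue suggests that they do. Mondino and Ryborz \cite{MR} showed that for Riemannian metrics in $C^0\cap H^1_\loc$ a distributional lower Ricci bound, together with a volume growth condition, is equivalent to the synthetic one. In particular it implies Myers' diameter bound.

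\medskip

In this paper we answer the question in the negative, already for continuous metrics and in vacuum. Our main result, Theorem \ref{thm:main}, provides for each $n\ge4$ a globally hyperbolic metric $g\in C^0\cap H^1_\loc$ on $\R\times\TT^{n-1}$ with $\Ric[g]=0$, which is a collapsing Kasner metric for $t<-1$ and an expanding one for $t>1$. It has a compact Cauchy hypersurface of constant negative mean curvature, its universal cover contains trapped spheres, and the genericity condition holds. Nevertheless the time separation from that hypersurface is unbounded and no causal geodesic leaves the spacetime in finite affine parameter. Moreover, almost every timelike and almost every null geodesic of the collapsing phase passes through the bounce.

The reason is that at this regularity the field equations place no restriction on the geometry at large scales. By Theorem \ref{thm:dense}, \emph{every} Lorentzian metric in dimension $n\geq4$ can be approximated in the fine $C^0$-topology by vacuum metrics in $C^0\cap H^1_\loc$. A smooth metric need not be changed on a closed set on which it is already a solution, and a cosmological constant or any continuous energy-momentum tensor may be prescribed. As further consequences, the timelike Bonnet--Myers theorem fails in this class, and Minkowski space has non-flat compactly supported vacuum perturbations (Corollary \ref{cor:further}).

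\medskip

The proof is an iteration in the tradition of Nash \cite{Nash} and of De Lellis and Sz\'ekelyhidi \cite{DS}. Each stage reduces an $L^1$-norm of the Ricci tensor of a smooth metric by a fixed factor. Three difficulties have to be overcome:
\begin{enumerate}
\item[(a)] Gravitational waves of small amplitude and high frequency have non-negative effective energy \cite{Bur,GW}, and uniform limits of smooth vacuum metrics inherit the strong energy condition, cf.\ \cite{MRS}. A bounce requires the opposite sign.
\item[(b)] In view of \cite{MR}, no mechanism that is also available in Riemannian signature can succeed.
\item[(c)] The perturbations have to be summable both in $C^0$ and in $H^1$.
\end{enumerate}

For (a) and (b) we use that the Lorentz group is not compact. A diffeomorphism can be almost isometric and still change the size of the components of the Ricci tensor by a large factor. For the metric $-2\,du\,dv+dy^2+dz^2$, the null rotation with parameter $b$ fixes $du$ and sends $dy$ to $dy+b\,du$. It therefore acts by
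\begin{equation}\label{eq:idea}
dy^2-b^2du^2\ \longmapsto\ dy^2+2b\,du\,dy .
\end{equation}
We place a source proportional to the left hand side on a strip in the null plane $\{u=z=0\}$, with a large and rapidly oscillating function $b=b(y)$. Its far field is that of a mass of size $\int b^2$, whose sign we may choose. We then apply an almost isometric diffeomorphism whose differential along the strip is the null rotation with parameter $b(y)$. The far field stays the same, but by \eqref{eq:idea} the $L^1$-norm of the source drops to about $\int|b|$. A dilute lattice of such particles absorbs a null component of the Ricci tensor of a given background and leaves almost no curvature in its place. The scalar curvature, which no diffeomorphism can reduce, is absorbed by a second and simpler kind of particle.

As for (c), the diffeomorphism involves exponentially small scales. But the strip has codimension two, so its $H^1$-cost depends only polynomially on the number of dyadic scales. Consequently a stage of amplitude $\delta$ costs only a power of $1/\delta$, and this is outweighed by the geometric decay of the error.

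\medskip

Several ingredients have precedents. That maps of small strain can rotate by large amounts goes back to John \cite{John}, and our function $b$ is the derivative of a lacunary sum of the kind studied by Zygmund \cite{Zyg}. The algebraic form of the diffeomorphism is that of Penrose's coordinate change for impulsive waves \cite{P72}. Perturbations concentrated on small sets are familiar from convex integration in fluid dynamics \cite{BV,MS}, and the scaling of our lattice is that of \cite{CiMu}. Lohkamp \cite{Loh} distributed local deformations to prove that Riemannian metrics of negative Ricci curvature are $C^0$-dense. The flexibility of the scalar curvature alone is known, see \cite{Nar} for indefinite and \cite{Loh,ART,Wan} for Riemannian metrics. Section \ref{sec:particles} uses the same second order effect as \cite{ART,Wan}.

The construction yields no H\"older modulus of continuity and no integrability of the connection beyond $L^2$, and it does not apply for $n=3$. It also makes no statement on the extendibility of maximal smooth developments, which is the subject of strong cosmic censorship.

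\medskip

Section \ref{sec:DC} recalls distributional curvature. In Section \ref{sec:particles} we define particles and construct those that absorb scalar curvature. Section \ref{sec:hiding} contains the key construction, based on \eqref{eq:idea}. One stage of the iteration is carried out in Section \ref{sec:stage}, and the main results follow in Section \ref{sec:main}. The geodesic flow across the bounce is treated in Appendix \ref{app:geod}.

\medskip

We end with our conventions. Manifolds are smooth, Hausdorff, second countable and of dimension $n\ge4$, and Lorentzian metrics have signature $(-,+,\dots,+)$. On a manifold, norms, integrals and the derivative $\nabla$ refer to a smooth background Riemannian metric $h$. Causal curves are locally Lipschitz, and a curve is inextendible if it has no endpoints. The time separation is $d_g$ and the scalar curvature is $\Sc[g]$. The mean curvature of a spacelike hypersurface is the divergence of its future unit normal.

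We write $\Sym$ for the symmetric bilinear forms on $\R^n$, with the Euclidean inner product $\langle\,,\rangle$ and norm $|\ |$. Products of covectors are symmetrised. We denote by $\K\subseteq\Sym$ the compact set of Lorentzian forms all of whose eigenvalues have modulus in $[\frac12,2]$. The notation $X\lesssim Y$ means $X\le CY$ with $C$ depending only on $n$. Likewise, the parameters $\eps$ and $\delta$ are called small if they lie below a positive threshold that depends only on $n$.

\section{Distributional curvature of $C^0\cap H^1$-metrics}\label{sec:DC}

\subsection{The field equations}

By a \emph{$C^0\cap H^1$-metric} we mean a continuous Lorentzian metric $g$ with components in $H^1_\loc$. Its Christoffel symbols lie in $L^2_\loc$, so that
\begin{equation}\label{eq:ric}
\Ric[g]_{ab}=\partial_c\Gamma^c_{ab}-\partial_a\Gamma^c_{cb}+\Gamma^c_{cd}\Gamma^d_{ab}-\Gamma^c_{ad}\Gamma^d_{cb}
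\end{equation}
defines a tensor distribution. We need the following case of the stability theorem of \cite{GT}.

\begin{Lemma}\label{lem:stab}
Let $g_j$ and $g$ be $C^0\cap H^1$-metrics with $g_j\to g$ in $C^0_\loc$ and in $H^1_\loc$. Then $\Ric[g_j]\to\Ric[g]$ in distributions.
\end{Lemma}
\begin{proof}
The inverse metrics converge locally uniformly. Hence the Christoffel symbols converge in $L^2_\loc$, and every term of \eqref{eq:ric} converges in distributions.
\end{proof}

A \emph{source} on $M$ is a continuous fibre-preserving map $S$ from the bundle of Lorentzian forms to the bundle of symmetric $(0,2)$-tensors. We study the equation $\Ric[g]=S(g)$. The Einstein equations with cosmological constant $\Lambda$ and a continuous energy-momentum tensor $T$ correspond to $S(g)=T+\frac{2\Lambda-\tr_gT}{n-2}\,g$. A metric with $\Ric[g]=0$ is called a vacuum metric. It trivially satisfies the distributional timelike and null energy conditions of \cite{G20,KOSS,CGHKS}.

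A \emph{geodesic} of a $C^0\cap H^1$-metric is a $C^1$-curve with locally absolutely continuous velocity that solves the geodesic equation almost everywhere. Here we fix an arbitrary Borel representative of the Christoffel symbols, which is the classical one on open sets where $g$ is smooth.

\subsection{Linearisation}

For smooth metrics, \eqref{eq:ric} has the form
\begin{equation}\label{eq:PQ}
\Ric[g]=P(g)\,\partial^2g+Q(g)(\partial g,\partial g),
\end{equation}
where the linear map $P(g)$ and the bilinear map $Q(g)$ depend smoothly on the value of $g$. Let $\gamma\in\K$ be a constant metric on $\R^n$. The linearisation of $\Ric$ at $\gamma$ is
\[
(L_\gamma w)_{ab}:=(P(\gamma)\partial^2w)_{ab}=\tfrac12\big(\partial_a\partial^cw_{cb}+\partial_b\partial^cw_{ca}-\Box_\gamma w_{ab}-\partial_a\partial_b\tr_\gamma w\big),
\]
with indices raised by $\gamma$. If $|w|\le\frac14$, then $\gamma+w$ is Lorentzian and
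\begin{equation}\label{eq:quad}
\big|\Ric[\gamma+w]-L_\gamma w\big|\lesssim|w||\partial^2w|+|\partial w|^2 .
\end{equation}
For a symmetric tensor field $T$ put $\widehat T:=T-\frac{\tr_\gamma T}{n-2}\gamma$. If $\partial^cT_{cb}=0$, then $\partial^c\widehat T_{cb}=\frac12\partial_b\tr_\gamma\widehat T$. Thus
\begin{equation}\label{eq:harm}
L_\gamma\widehat T=-\tfrac12\Box_\gamma\widehat T\qquad\text{if $T$ is divergence-free.}
\end{equation}

\section{Particles}\label{sec:particles}

Our building blocks are perturbations of a constant metric that depend on three spacelike variables and look like a point mass from afar.

\begin{definition}(Particles)\label{def:particle}

\noindent Let $\gamma\in\K$ and let $\xi=(\xi^1,\xi^2,\xi^3):\R^n\to\R^3$ be linear with $\gamma^{-1}(d\xi^i,d\xi^j)=\delta^{ij}$. Let $A=m\,\widehat{(k^\flat)^2}$, where $m\in\R$, $k\in\ker\xi$ and $k^\flat=\gamma(k,\cdot)$. A \emph{particle over $\gamma$ with charge $A$} is a smooth map $W:\R^n\to\Sym$ with $|W|\le\frac18$ that depends only on $\xi$ and satisfies
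\begin{equation}\label{eq:asymp}
\partial^j\Big(W-\frac{A}{2\pi|\xi|}\Big)=O(|\xi|^{-2-j})\qquad(|\xi|\to\infty,\ j=0,1,2).
\end{equation}
\end{definition}

The map $\xi$ is part of the data. We regard functions of $\xi$ as functions on $\R^n$ or on $\R^3$ as convenient. The symbol $\partial$ always denotes derivatives in the standard coordinates of $\R^n$, and $\int\cdots d\xi$ is an integral over $\R^3$. On functions of $\xi$ the operator $\Box_\gamma$ is the Laplacian $\Delta$ of $\R^3$. Since $\varphi(\xi)(k^\flat)^2$ is divergence-free for every function $\varphi$, \eqref{eq:harm} gives
\begin{equation}\label{eq:LA}
L_\gamma(\varphi A)=-\tfrac12(\Delta\varphi)A .
\end{equation}
In particular, $A/(2\pi|\xi|)$ has linearised Ricci tensor $A$ times the Dirac measure at $\xi=0$.

\begin{remark}\label{rem:scaling}
We will use two operations on particles.
\begin{enumerate}
\item For $a>0$, the map $W(\cdot/a)$ is a particle with charge $aA$. The $d\xi$-integrals of $|\partial W|^2$, $|\Ric[\gamma+W]|$ and $|\Sc[\gamma+W]|$ are also multiplied by $a$.
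\item For $J\in GL(n)$, the pull-back $J^*W$ is a particle over $J^*\gamma$, with variables $\xi\circ J$ and charge $J^*A$, provided that $J^*\gamma\in\K$ and $|J^*W|\le\frac18$. If $|J|+|J^{-1}|\lesssim1$, then $\sup|W|$ and the integrals in (i) change only by factors $\lesssim1$.
\end{enumerate}
\end{remark}

\begin{Proposition}(Scalar particles)\label{prop:scalar}

\noindent Let $\eps>0$ be small, $\gamma\in\K$ and $\tau\ne0$. Then there is a particle $W$ over $\gamma$ with charge $A$ such that $|W|\lesssim\eps$, $\tr_\gamma A=\tau$, $|A|\lesssim|\tau|$, and
\[
\int|\partial W|^2d\xi\lesssim|\tau|,\qquad\int|\Ric[\gamma+W]|\,d\xi\lesssim\eps^{-1}|\tau|,\qquad\int|\Sc[\gamma+W]|\,d\xi\lesssim\eps|\tau| .
\]
\end{Proposition}
\begin{proof}
By Remark \ref{rem:scaling}(ii) we may assume that $\gamma=-dt^2+dx^2+dy^2+dz^2+\cdots$. We take $\xi=(x,y,z)$ and $k=\partial_t$. Fix $0\ne\psi\in C_c^\infty(\R^3)$ and let $U$ be one of
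\begin{align*}
U_+&=2\,dt\,(\psi_z\,dy-\psi_y\,dz),\\
U_-&=\psi_{zz}\,dy^2-2\psi_{yz}\,dy\,dz+\psi_{yy}\,dz^2+(\psi_{yy}+\psi_{zz})\,dt^2 .
\end{align*}
Both are trace-free and divergence-free, so $L_\gamma U=-\frac12\Delta U$ is trace-free. For $g_\eps=\gamma+\eps U$ we therefore have $\Sc[g_\eps]=\eps^2f+O(\eps^3)$ with some $f\in C_c^\infty(\R^3)$, and the Einstein tensor is $G[g_\eps]=-\frac\eps2\Delta U+O(\eps^2)$. The first variation formula for the Einstein--Hilbert action reads
\[
\frac{d}{d\eps}\int\Sc[g_\eps]\,|\det g_\eps|^{1/2}d\xi=-\int G[g_\eps]^{ab}U_{ab}\,|\det g_\eps|^{1/2}d\xi .
\]
It applies because the divergence term comes from a vector field that depends only on $\xi$ and has compact support in $\xi$. Comparing the terms of order $\eps$ we find
\[
\int f\,d\xi=-\frac14\sum_{i=1}^3\int\partial_{\xi^i}U^{ab}\,\partial_{\xi^i}U_{ab}\,d\xi .
\]
This is positive for $U_+$ and negative for $U_-$.

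Let $A_0=\widehat{dt^2}$, so that $\tr_\gamma A_0=\frac2{n-2}$. Let $\varphi=-(n-2)\,f*\frac1{4\pi|\xi|}$. By \eqref{eq:LA}, $\tr_\gamma L_\gamma(\varphi A_0)=-f$. Hence
\[
W:=\eps U+\eps^2\varphi A_0
\]
satisfies $\Sc[\gamma+W]=O(\eps^3)$ and $\Ric[\gamma+W]=O(\eps)$ on a fixed ball containing the support of $\psi$ in its interior. Outside this ball $L_\gamma W=0$, and \eqref{eq:quad} gives $\Ric[\gamma+W]=O(\eps^4|\xi|^{-4})$. Moreover, $\int|\partial W|^2d\xi\lesssim\eps^2$, and $W$ is a particle with charge $A=-\frac{n-2}2\eps^2(\int f)A_0$, whose trace is $-\eps^2\int f$. We choose $U$ so that this trace has the sign of $\tau$, and rescale by Remark \ref{rem:scaling}(i).
\end{proof}

\section{Hidden mass}\label{sec:hiding}

In this section we construct particles whose entire Ricci tensor is small compared with their charge. We use coordinates $(u,v,y,z,x')\in\R^4\times\R^{n-4}$ and the metric
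\[
\eta=-2\,du\,dv+dy^2+dz^2+|dx'|^2 .
\]
Throughout, $\eps>0$ is small and $N:=\lceil\eps^{-4}\rceil$. A quantity is called \emph{moderate} if its modulus is at most $\eps^{-C}$, with $C$ depending only on $n$. We fix $\sigma\in C_c^\infty((-1,1))$ with $0\le\sigma\le1$ and $\sigma=1$ on $[-\frac12,\frac12]$, and we put
\[
r:=(u^2+z^2)^{1/2},\qquad\mathcal T:=\{r\le\tfrac12,\ |y|\le1\}\subseteq\R^n .
\]

\begin{Lemma}(Almost isometries with large null rotation)\label{lem:Phi}

\noindent There are smooth functions $b(y)$ and $B(u,y,z)$ and a diffeomorphism $\Phi$ of $\R^n$ with the following properties.
\begin{enumerate}
\item The function $b$ is supported in $(-1,1)$ and satisfies $|b|\lesssim\eps^{-3}$ and $|b'|\lesssim2^N$. Its norm $\beta:=\|b\|_{L^2}$ is at least $1/(2\eps)$.
\item $\Phi$ is the identity outside $\mathcal T$ and commutes with the translations in $v$ and $x'$. On the variables $(u,y,z)$ it acts by $(u,y,z)\mapsto(u,y+uB,z)$, with Jacobian in $[\frac12,2]$. For $r\le2^{-N-1}$ we have $B=b(y)$.
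\item $|\Phi^*\eta-\eta|\lesssim\eps$ and $|\partial\Phi|\lesssim\eps^{-6}$, and $\int|\partial^2\Phi|^2\,du\,dy\,dz$ is moderate.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $f_j(y)=(2\pi)^{-1}2^{-j}\sigma(y)\sin(2\pi2^jy)$ and set
\[
b:=\eps\sum_{j=1}^Nf_j',\qquad F(u,y,z):=\eps\sum_{j=1}^N\sigma(2^jr)f_j(y),\qquad B:=F_y .
\]
On $[-\frac12,\frac12]$ we have $b=\eps\sum_j\cos(2\pi2^jy)$, so $\beta^2\ge\eps^2N/2$ by orthogonality. The other claims in (i) are clear, and so is the identity $B=b$ for $r\le2^{-N-1}$.

The $j$-th summand of $F$ is smooth and vanishes for $r\ge2^{-j}$. Its derivatives of order $i\le3$ are $\lesssim\eps2^{j(i-1)}$. Its derivatives with respect to $u$ and $z$ vanish unless $2^{-j-1}<r<2^{-j}$, and these annuli are disjoint. With $r_N:=r+2^{-N}$ we obtain
\begin{equation}\label{eq:F}
|F_u|+|F_z|\lesssim\eps,\qquad|B|\lesssim\eps^{-3},\qquad|\partial^2F|\lesssim\eps\,r_N^{-1},\qquad|\partial^3F|\lesssim\eps\,r_N^{-2}.
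\end{equation}
Define
\[
\Phi(u,v,y,z,x'):=\big(u,\ v+F+\tfrac12uB^2,\ y+uB,\ z,\ x'\big).
\]
By \eqref{eq:F}, $|uB_y|\lesssim\eps$. So $y\mapsto y+uB$ is a diffeomorphism of $\R$ for each $(u,z)$, with derivative in $[\frac12,2]$. Hence $\Phi$ is a diffeomorphism and (ii) holds.

Consider the one-forms $\alpha:=dy+u\,dB$ and $\omega:=dv+F_u\,du+F_z\,dz$. Since $F_y=B$,
\begin{equation}\label{eq:dPhi}
\Phi^*dy=\alpha+B\,du,\qquad\Phi^*dv=\omega+B\alpha+\tfrac12B^2du .
\end{equation}
These are the formulae of a null rotation, and the terms involving $B$ explicitly cancel in the pull-back of $\eta$:
\[
\Phi^*\eta=-2\,du\,\omega+\alpha^2+dz^2+|dx'|^2 .
\]
By \eqref{eq:F} we have $|\alpha-dy|+|\omega-dv|\lesssim\eps$, so $|\Phi^*\eta-\eta|\lesssim\eps$. We also have $|\partial\alpha|+|\partial\omega|+|\partial B|\lesssim\eps\,r_N^{-1}$. Thus \eqref{eq:dPhi} gives $|\partial\Phi|\lesssim\eps^{-6}$ and $|\partial^2\Phi|\lesssim\eps^{-2}r_N^{-1}$. Finally, $\int_{r\le1/2}r_N^{-2}\,du\,dz\lesssim N$, which is moderate.
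\end{proof}

\begin{Proposition}(Null particles)\label{prop:null}

\noindent There is $q_0=q_0(n)>0$ with the following property. Let $\eps>0$ be small, $\gamma\in\K$ and $\mu\ne0$, and let $\nu$ be a $\gamma$-null covector with $|\nu|=1$. Then there is a particle $W$ over $\gamma$ with charge $A$ such that $|W|\lesssim\eps$, $|A-\mu\nu^2|\lesssim\eps|\mu|$, and
\[
\int|\partial W|^2d\xi\le\eps^{-q_0}|\mu|,\qquad\int|\Ric[\gamma+W]|\,d\xi\lesssim\eps|\mu| .
\]
\end{Proposition}
\begin{proof}
On functions of $(u,y,z)$ the operator $\Box_\eta$ is degenerate, so we first make $\partial_v$ slightly timelike. Put
\[
\kappa:=\eps^{13},\qquad\eta_\kappa:=\eta-\kappa\,dv^2,\qquad\xi:=(\kappa^{-1/2}u,\,y,\,z),\qquad k:=-\partial_v .
\]
Then $\eta_\kappa\in\K$ and $\eta_\kappa^{-1}(du,du)=\kappa$, so $\xi$ is as in Definition \ref{def:particle}. We have $k^\flat=du+\kappa\,dv$, $\eta_\kappa(k,k)=-\kappa$, and $d\xi=\kappa^{-1/2}du\,dy\,dz$. Until the last step, traces and divergences refer to $\eta_\kappa$.

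\medskip\noindent\emph{The source.} Fix $0\le\rho\in C_c^\infty((-1,1))$ with integral one. Let $s:=4^{-N}$ and $\rho_s:=s^{-1}\rho(\cdot/s)$. Let $a(z)$ be the solution of $a''=\rho_s$ with $a(0)=a'(0)=0$, so that $|a'|\le1$. With the Airy stress function $\psi(y,z):=\sigma(y/2)\sigma(z/2)a(z)$ we define
\[
T:=\rho_s(u)\Big(\psi_{zz}\,dy^2-2\psi_{yz}\,dy\,dz+\psi_{yy}\,dz^2-\rho_s(z)\,b(y)^2\,(k^\flat)^2\Big).
\]
This field is smooth and supported in $\{|u|\le s,\ |y|\le2,\ |z|\le2\}\subseteq\{|\xi|\le3\}$. The first three terms together are divergence-free, and so is the last one, because its coefficient does not depend on $v$. The derivatives of $\psi$ integrate to zero, so
\begin{equation}\label{eq:intT}
\int T\,du\,dy\,dz=-\beta^2(k^\flat)^2 .
\end{equation}
On $\mathcal T$ we have $\psi=a(z)$, and hence
\begin{equation}\label{eq:Ttube}
T=\rho_s(u)\rho_s(z)\big(dy^2-b(y)^2(k^\flat)^2\big)\qquad\text{on }\mathcal T .
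\end{equation}
Furthermore, $|\partial^2\psi|\lesssim1+\rho_s(z)$, the last term of $T$ is supported in $\mathcal T$, and $\kappa\beta^2\lesssim1$. Therefore
\begin{equation}\label{eq:Tbounds}
|T|\lesssim\eps^{-6}\rho_s(u)(1+\rho_s(z)),\qquad\int\big(1_{\R^n\setminus\mathcal T}\,|T|+|\tr T|\big)\,du\,dy\,dz\lesssim1 .
\end{equation}
In particular, $\|\widehat T\|_{L^1(d\xi)}$ is moderate and $\|\widehat T\|_{L^\infty}\lesssim\eps^{-6}16^N$.

\medskip\noindent\emph{Its field.} Let $H:=\widehat T*\frac1{2\pi|\xi|}$, the convolution being taken in $\xi$. Since $T*\frac1{2\pi|\xi|}$ is divergence-free, \eqref{eq:harm} gives
\begin{equation}\label{eq:LH}
L_{\eta_\kappa}H=-\tfrac12\Delta H=\widehat T .
\end{equation}
We claim that
\begin{equation}\label{eq:Hmod}
\sup|H|,\qquad\int|\partial H|^2d\xi,\qquad\int|H||\partial^2H|\,d\xi\qquad\text{are moderate.}
\end{equation}
As $\kappa^{-1}$ is moderate, we may replace $\partial$ by the gradient $\nabla_\xi$ here. The integral of $|\xi-\tilde\xi|^{-1}$ over $|\tilde y|\le2$ is $\lesssim\log(2+|z-\tilde z|^{-1})$. So \eqref{eq:Tbounds} yields
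\[
|H|\lesssim\eps^{-6}\kappa^{-1/2}\int_{-2}^2(1+\rho_s(\tilde z))\log\big(2+|z-\tilde z|^{-1}\big)\,d\tilde z\lesssim\eps^{-6}\kappa^{-1/2}\log\frac1s .
\]
This is moderate, since $\log\frac1s=N\log4$. Then $\int|\nabla_\xi H|^2d\xi=2\int\langle H,\widehat T\rangle\,d\xi$ is moderate too. For the third quantity we use the Calder\'on--Zygmund inequality for the Newtonian potential, whose constant is $\lesssim(p-1)^{-1}$ for $1<p\le2$ \cite[Ch.\ II, III]{Stein}. With $p=1+1/N$ it gives
\[
\|\nabla_\xi^2H\|_{L^p}\lesssim N\|\widehat T\|_{L^p}\le N\,\|\widehat T\|_{L^1}^{N/(N+1)}\,\|\widehat T\|_{L^\infty}^{1/(N+1)},
\]
which is moderate. By H\"older's inequality, so is the integral of $|H||\nabla_\xi^2H|$ over $\{|\xi|\le6\}$. For $|\xi|\ge6$ and $j\le2$ we have $|\nabla_\xi^jH|\lesssim\|\widehat T\|_{L^1}|\xi|^{-1-j}$. This proves \eqref{eq:Hmod}.

\medskip\noindent\emph{The particle.} Let $t=\pm\eps^{C_1}$, where $C_1=C_1(n)$ is so large that
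\begin{equation}\label{eq:t}
|t|\,\eps^{-12}\Big(\sup|H|+\int\big(|\partial H|^2+|H||\partial^2H|\big)\,d\xi\Big)\le\eps .
\end{equation}
With $\Phi$ from Lemma \ref{lem:Phi} we set
\[
W:=\Phi^*(\eta_\kappa+tH)-\eta_\kappa=(\Phi^*\eta-\eta)-\kappa\big((\Phi^*dv)^2-dv^2\big)+t\,\Phi^*H .
\]
By Lemma \ref{lem:Phi}(iii), the choice of $\kappa$, and \eqref{eq:t}, each of the three terms is $\lesssim\eps$. The field $W$ depends only on $\xi$, and it equals $tH$ outside $\mathcal T$, hence for large $|\xi|$. By \eqref{eq:intT} it is a particle over $\eta_\kappa$ with charge
\begin{equation}\label{eq:charge}
A=t\int\widehat T\,d\xi=m\,\widehat{(k^\flat)^2}=m\big(du^2+O(\kappa)\big),\qquad m:=-t\,\kappa^{-1/2}\beta^2 .
\end{equation}
Note that $|m|\ge|t|$, so $1/m$ is moderate. We have $|\partial W|\lesssim|\partial\Phi||\partial^2\Phi|+|\partial\Phi|^3\,|\partial H|\circ\Phi$. By Lemma \ref{lem:Phi} and \eqref{eq:Hmod}, the quotient $|m|^{-1}\int|\partial W|^2d\xi$ is therefore moderate.

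\medskip\noindent\emph{Its curvature.} We have $\Ric[\eta_\kappa+W]=\Phi^*\Ric[\eta_\kappa+tH]$. So \eqref{eq:quad}, \eqref{eq:LH}, \eqref{eq:t} and the bounds on $\partial\Phi$ and on the Jacobian give
\begin{equation}\label{eq:nonlin}
\int\big|\Ric[\eta_\kappa+W]-t\,\Phi^*\widehat T\big|\,d\xi\lesssim\eps|t|\le\eps|m| .
\end{equation}
Next we compute $\Phi^*T$ on $\mathcal T$. The map $\Phi$ preserves $\mathcal T$, $u$ and $z$. By \eqref{eq:Ttube} only points with $|u|,|z|\le s$ matter, and near these $B=b(y)$. At such points, Lemma \ref{lem:Phi} gives
\begin{align*}
\Phi^*dy&=(1+ub')\,dy+b\,du=dy+b\,du+O(2^{-N}),\\
b(y+ub(y))&=b(y)+O(\eps^{-3}2^{-N}),\\
\Phi^*k^\flat&=du+\kappa\,\Phi^*dv=du+O(\eps^7).
\end{align*}
Since $b^2\lesssim\eps^{-6}$, the cancellation \eqref{eq:idea} takes place up to a bounded error:
\[
\Phi^*T=\rho_s(u)\rho_s(z)\big(dy^2+2b(y)\,du\,dy+O(1)\big)\qquad\text{on }\mathcal T .
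\]
Outside $\mathcal T$ we have $\Phi^*T=T$. Also $|\Phi^*\widehat T-\Phi^*T|\lesssim|\tr T|\circ\Phi$, because $|\Phi^*\eta_\kappa|\lesssim1$. Together with \eqref{eq:Tbounds} and Lemma \ref{lem:Phi}(i) we obtain
\[
\int|\Phi^*\widehat T|\,du\,dy\,dz\lesssim1+\int|b|\,dy\lesssim\beta\lesssim\eps\beta^2 .
\]
Multiplying by $|t|\kappa^{-1/2}$ and using \eqref{eq:charge} and \eqref{eq:nonlin}, we arrive at $\int|\Ric[\eta_\kappa+W]|\,d\xi\lesssim\eps|m|$.

\medskip\noindent\emph{Normalisation.} We choose the sign of $t$ so that $m$ has the sign of $\mu$. After rescaling as in Remark \ref{rem:scaling}(i) we have $m=\mu$. There is $J_0\in GL(n)$ with $J_0^*\eta=\gamma$, $J_0^*du=\nu$ and $|J_0|+|J_0^{-1}|\lesssim1$. To find it, bring $\gamma$ to standard form and then apply a spatial rotation, a bounded boost and possibly $-\mathrm{id}$. Further, $\eta_\kappa=J_\kappa^*\eta$, where $J_\kappa$ replaces $u$ by $u+\kappa v/2$. Then $J:=J_\kappa^{-1}J_0$ satisfies $J^*\eta_\kappa=\gamma$ and $J^*du=\nu+O(\kappa)$. By Remark \ref{rem:scaling}(ii), $J^*W$ has all the required properties.
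\end{proof}

\section{Absorbing curvature}\label{sec:stage}

A scalar particle reduces the trace of the error at the price of a larger trace-free error. We therefore give the trace more weight. For $\delta>0$, a Lorentzian form $\gamma$ and $E\in\Sym$ we put
\[
e_\delta(\gamma,E):=|\tr_\gamma E|+\delta^2|E| .
\]
This is a norm in $E$, and it is increasing in $\delta$. In this norm one of our two kinds of particles always achieves a definite gain.

\begin{Lemma}\label{lem:gain}
There are constants $\lambda\in(0,1)$ and $C_0,q,\delta_0>0$, depending only on $n$ and with $C_0\delta_0\le\frac18$, such that the following holds. For $0<\delta\le\delta_0$, $\gamma\in\K$ and $0\ne E\in\Sym$ there is a particle $W$ over $\gamma$ with charge $A$ such that $|W|\le C_0\delta$, $\int|\partial W|^2d\xi\le\delta^{-q}e_\delta(\gamma,E)$, and
\begin{equation}\label{eq:gain}
e_\delta(\gamma,E-A)+\int e_\delta\big(\gamma+W,\Ric[\gamma+W]\big)\,d\xi\le(1-\lambda)\,e_\delta(\gamma,E).
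\end{equation}
\end{Lemma}
\begin{proof}
Write $\tau=\tr_\gamma E$ and $e=e_\delta(\gamma,E)$.

Suppose first that $|\tau|\ge\delta^2|E|$, so that $|\tau|\ge e/2$. We take $W$ from Proposition \ref{prop:scalar} with $\eps=\delta$. Then $E-A$ is trace-free, and the left hand side of \eqref{eq:gain} is at most $\delta^2|E|+C\delta|\tau|$. For small $\delta$ this is at most $e-|\tau|/2\le3e/4$. Also $\int|\partial W|^2d\xi\lesssim e$.

Now suppose that $|\tau|<\delta^2|E|$, so that $\delta^2|E|\ge e/2$. A quadratic form on covectors that vanishes on the null cone is a multiple of $\gamma^{-1}$. Hence the squares of $\gamma$-null covectors span the space of $\gamma$-trace-free forms. By compactness there is $c_0=c_0(n)\in(0,1)$ such that, whenever $\gamma\in\K$ and $|\tr_\gamma E|\le c_0|E|$, some $\gamma$-null covector $\nu$ with $|\nu|=1$ satisfies $|\langle E,\nu^2\rangle|\ge c_0|E|$. For small $\delta$ we may choose such a $\nu$. With $\mu:=\langle E,\nu^2\rangle$ we have
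\[
|E-\mu\nu^2|=(|E|^2-\mu^2)^{1/2}\le\big(1-\tfrac12c_0^2\big)|E|,\qquad\tr_\gamma(E-\mu\nu^2)=\tau .
\]
We take $W$ from Proposition \ref{prop:null} with $\eps=\delta^3$. Then the left hand side of \eqref{eq:gain} is at most
\[
|\tau|+\big(1-\tfrac12c_0^2\big)\delta^2|E|+C\delta^3|E|\le e-\tfrac14c_0^2\delta^2|E|\le\big(1-\tfrac18c_0^2\big)e
\]
for small $\delta$. Moreover, $\int|\partial W|^2d\xi\le\delta^{-3q_0}|E|\le\delta^{-3q_0-2}e$. So we may take $\lambda=c_0^2/8$ and $q=3q_0+2$.
\end{proof}

Next we arrange copies of a particle in a lattice. Their far fields then produce a uniform Ricci tensor opposite to their charge. Let $D_R:=[-\frac R2,\frac R2]^3$.

\begin{Lemma}(Lattices of particles)\label{lem:lattice}

\noindent Let $W$ be a particle over $\gamma$ with charge $A$. For large $R$ there is a smooth $R\Z^3$-periodic field $W_R(\xi)$ such that, as $R\to\infty$,
\begin{gather}
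\sup_{D_R}|\partial^j(W_R-W)|=O(R^{-1-j})\qquad(j=0,1,2),\label{eq:WR}\\
\int_{D_R}\big|\Ric[\gamma+W_R]-\Ric[\gamma+W]+R^{-3}A\big|\,d\xi\to0 .\label{eq:RicWR}
\end{gather}
\end{Lemma}
\begin{proof}
Here constants may depend on $W$. Let $G$ be a $\Z^3$-periodic Green function, so that $1-\Delta G$ is the sum of the Dirac measures at the points of $\Z^3$. Then $\varphi:=G-\frac1{4\pi|\xi|}$ is smooth near $D_1$, and $\Delta\varphi=1$ there. Let $\zeta$ be a cut-off function supported in the interior of $D_1$ and equal to $1$ near $0$. On $D_R$ we set
\[
W_R:=W+\frac2R\,\varphi(\xi/R)A+\big(\zeta(\xi/R)-1\big)\Big(W-\frac A{2\pi|\xi|}\Big).
\]
Near $\partial D_R$ this equals $\frac2RG(\xi/R)A$, so it has a smooth periodic extension. By \eqref{eq:asymp} the derivatives of order $j\le2$ of the last term are $O(R^{-2-j})$. This gives \eqref{eq:WR} and, by \eqref{eq:LA},
\[
L_\gamma(W_R-W)=-R^{-3}A+O(R^{-4})\qquad\text{on }D_R .
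\]
On $D_R$, both $\partial^jW$ and $\partial^jW_R$ are $O((1+|\xi|)^{-1-j})$. The nonlinear part of $\Ric[\gamma+w]$ is $(P(\gamma+w)-P(\gamma))\partial^2w+Q(\gamma+w)(\partial w,\partial w)$. By \eqref{eq:WR}, its values for $w=W_R$ and for $w=W$ differ by $O(R^{-1}(1+|\xi|)^{-3})$. Hence the integral in \eqref{eq:RicWR} is $O(R^{-1}\log R)$.
\end{proof}

We now pass to a manifold $M$ with background metric $h$ and a source $S$. We call a smooth Lorentzian metric $g$ \emph{admissible} if at each point its matrix in an $h$-orthonormal basis lies in $\K$. For any smooth Lorentzian metric we write
\[
E[g]:=\Ric[g]-S(g),\qquad e_\delta[g]:=|\tr_gE[g]|+\delta^2|E[g]| .
\]

\begin{Lemma}\label{lem:local}
Let $g$ be admissible, $0<\delta\le\delta_0$ and $\iota>0$, and let $p\in M$ be a point with $E[g](p)\ne0$. Let $\BB_\ell$ be the open $h$-ball of radius $\ell$ about $p$. For all sufficiently small $\ell$ there is a smooth symmetric tensor field $w$ with compact support in $\BB_\ell$ such that $|w|\le2C_0\delta$, $\int(|w|+|\nabla w|)\le\iota\,\mathrm{vol}(\BB_\ell)$, and
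\[
\int|\nabla w|^2\le2\delta^{-q}\int_{\BB_\ell}e_\delta[g],\qquad\int_{\BB_\ell}e_\delta[g+w]\le\Big(1-\frac\lambda2\Big)\int_{\BB_\ell}e_\delta[g].
\]
\end{Lemma}
\begin{proof}
We work in $h$-normal coordinates at $p$. On $\BB_\ell$, norms and volumes agree with the Euclidean ones up to factors that tend to $1$ as $\ell\to0$, and $\nabla w=\partial w+O(|w|)$. So we may compute with Euclidean quantities. We write $\av$ for the mean over $\BB_\ell$, and we call a term \emph{negligible} if the mean of its norm tends to $0$ with $\ell$.

Let $\gamma=g(p)$, $E=E[g](p)$ and $e=e_\delta(\gamma,E)>0$. Then $\av e_\delta[g]\to e$. Take $W$ and $A$ from Lemma \ref{lem:gain}. They stay fixed, and constants in this proof may depend on them and on $g$. Put $R:=\ell^{-4}$. For $x\in\R^n$ let $\tilde x\in D_R$ represent $\xi(x)/\ell^6$ modulo $R\Z^3$, and define
\[
V(x):=W_R(\tilde x),\qquad Z(x):=R^3\,\Ric[\gamma+W](\tilde x).
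\]
Each derivative of $V$ produces a factor $\ell^{-6}$, and $\ell^{-12}=R^3$.

\medskip\noindent\emph{Averages.} Complete $\xi$ to a system of linear coordinates. In these coordinates, functions of $\tilde x$ are periodic with respect to $\ell^2\Z^n$. Let $D\subseteq\R^n$ be a fixed ball or annulus. Covering $\ell D$ by period cells, we find for every $f\ge0$ on $D_R$
\begin{equation}\label{eq:av}
\ell^{-n}\int_{\ell D}f(\tilde x)\,dx\le\big(\mathrm{vol}(D)+o(1)\big)\,R^{-3}\int_{D_R}f\,d\xi ,
\end{equation}
where the term $o(1)$ is independent of $f$. Lemma \ref{lem:lattice} and the bound $\partial^jW_R=O((1+|\xi|)^{-1-j})$ on $D_R$ now give
\begin{equation}\label{eq:V}
\begin{gathered}
\av|V|=O(\ell^4),\qquad\av|\partial V|=O(\ell^2),\qquad\av|\partial^2V|=O(|\log\ell|),\\
\limsup_{\ell\to0}\av|\partial V|^2\le\int|\partial W|^2d\xi,\qquad\av|Z|=O(1),\qquad\av\big|\Ric[\gamma+V]-Z+A\big|\to0 .
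\end{gathered}
\end{equation}

\medskip\noindent\emph{The perturbation.} Let $\theta\in(0,1)$, to be fixed below. Let $\chi_0$, with $0\le\chi_0\le1$, be smooth with compact support in the unit ball, and equal to $1$ on the concentric ball of relative volume $1-\theta$. Put $\chi:=\chi_0(\cdot/\ell)$ and $w:=\chi V$. By \eqref{eq:WR}, $|w|\le2C_0\delta$ for small $\ell$. We have $\partial w=\chi\,\partial V+O(\ell^{-1}|V|)$. So \eqref{eq:V} shows that $w$ and $\partial w$ are negligible and that $\limsup\av|\nabla w|^2\le\delta^{-q}e$. This proves all claims but the last.

By \eqref{eq:PQ}, and since $g=\gamma+O(\ell)$,
\begin{align*}
\Ric[g+w]-\Ric[g]={}&\chi P(\gamma+w)\,\partial^2V+\chi^2Q(\gamma+w)(\partial V,\partial V)\\
&+O\big(\ell|\partial^2V|+\ell|\partial V|^2+\ell^{-1}|\partial V|+\ell^{-2}|V|\big).
\end{align*}
The second line is negligible by \eqref{eq:V}. So is $E[g]-E$. So is $S(g+w)-S(g)$, because $S$ is uniformly continuous on compact sets and $w$ is negligible. Hence, up to negligible terms,
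\begin{equation}\label{eq:newE}
E[g+w]=E+\chi P(\gamma+w)\,\partial^2V+\chi^2Q(\gamma+w)(\partial V,\partial V).
\end{equation}

\medskip\noindent\emph{The inner ball.} Here $\chi=1$, and the right hand side of \eqref{eq:newE} is $E+\Ric[\gamma+V]$. This equals $(E-A)+Z$ up to a negligible term. The difference $g+w-\gamma$ is negligible. The difference $g+w-\gamma-W(\tilde x)$ tends to $0$ uniformly by \eqref{eq:WR}, while $\av|Z|$ is bounded. Up to negligible terms we therefore have
\[
e_\delta[g+w]\le e_\delta(g+w,E-A)+e_\delta(g+w,Z)=e_\delta(\gamma,E-A)+e_\delta\big(\gamma+W(\tilde x),Z\big).
\]
By \eqref{eq:av} and \eqref{eq:gain}, the inner ball contributes at most $(1-\lambda)e+o(1)$ to $\av e_\delta[g+w]$.

\medskip\noindent\emph{The annulus.} By \eqref{eq:quad}, the right hand side of \eqref{eq:newE} is
\[
\lesssim|E|+|\Ric[\gamma+V]|+|V||\partial^2V|+|\partial V|^2 .
\]
The integral of $|\Ric[\gamma+W_R]|+|W_R||\partial^2W_R|+|\partial W_R|^2$ over $D_R$ is bounded independently of $R$. By \eqref{eq:av}, the annulus therefore contributes at most $K\theta+o(1)$ to $\av e_\delta[g+w]$, where $K$ does not depend on $\theta$ or $\chi_0$. We fix $\theta$ with $K\theta\le\lambda e/4$. Then $\limsup\av e_\delta[g+w]\le(1-\frac34\lambda)e$, which gives the last claim.
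\end{proof}

\begin{Proposition}(One stage)\label{prop:stage}

\noindent Let $g$ be admissible, let $\Omega\subseteq M$ be open and relatively compact, and let $0<\delta\le\delta_0$ and $\iota>0$. Then there is a smooth symmetric tensor field $w$ with compact support in $\Omega$ such that $|w|\le2C_0\delta$, $\int(|w|+|\nabla w|)\le\iota$, and
\[
\int|\nabla w|^2\le2\delta^{-q}\int_\Omega e_\delta[g],\qquad\int_\Omega e_\delta[g+w]\le\Big(1-\frac\lambda4\Big)\int_\Omega e_\delta[g].
\]
\end{Proposition}
\begin{proof}
If $E[g]=0$ on $\Omega$ we take $w=0$. Otherwise, each point of the open set $\Omega\cap\{E[g]\ne0\}$ is the centre of arbitrarily small balls contained in that set to which Lemma \ref{lem:local} applies, with $\iota/\mathrm{vol}(\Omega)$ in place of $\iota$. By Vitali's covering theorem, finitely many disjoint such balls carry at least half of $\int_\Omega e_\delta[g]$. Let $w$ be the sum of the corresponding perturbations.
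\end{proof}

\section{The main results}\label{sec:main}

Iterating Proposition \ref{prop:stage} gives the density theorem.

\begin{Theorem}(Every metric is a limit of solutions)\label{thm:dense}

\noindent Let $g_0$ be a smooth Lorentzian metric on a manifold $M$ of dimension $n\ge4$. Let $S$ be a source, let $\Omega\subseteq M$ be open, and let $\epsilon_0:M\to(0,\infty)$ be continuous. Then there is a $C^0\cap H^1$-metric $g$ on $M$ with the following properties.
\begin{enumerate}
\item $|g-g_0|\le\epsilon_0$ on $M$, and $g=g_0$ on $M\setminus\Omega$.
\item $\Ric[g]=1_\Omega\,S(g)+1_{M\setminus\Omega}\,\Ric[g_0]$ as distributions on $M$.
\item There are smooth Lorentzian metrics $g_j$ satisfying (i) such that $g_j\to g$ in $C^0_\loc$ and in $H^1_\loc$, and $\Ric[g_j]\to\Ric[g]$ in $L^1_\loc$.
\end{enumerate}
In particular, the vacuum $C^0\cap H^1$-metrics are dense among all continuous Lorentzian metrics on $M$ in the fine $C^0$-topology.
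\end{Theorem}
\begin{proof}
Since $\epsilon_0$ is arbitrary, the statement does not depend on $h$. We choose $h$ so that $g_0$ has eigenvalues $\pm1$ with respect to it, and we assume $\epsilon_0\le\frac12$. Then every smooth metric satisfying (i) is admissible.

First let $\Omega$ be relatively compact. Choose $0<\delta_*\le\delta_0$ with $4C_0\delta_*\le\inf_\Omega\epsilon_0$, and put $\delta(j):=\delta_*(j+1)^{-2}$. For $j\ge0$ define $g_{j+1}:=g_j+w_j$, where $w_j$ is given by Proposition \ref{prop:stage} for $g_j$, $\delta(j)$ and some $\iota_j>0$. The number $\iota_j$ is arbitrary and may be chosen after $g_j$ is known; this freedom is used only in Appendix \ref{app:geod}. Since $\sum_j2C_0\delta(j)\le4C_0\delta_*$, all $g_j$ satisfy (i), so the induction continues. They converge uniformly to a continuous Lorentzian metric $g$ satisfying (i).

Let $m_j:=\int_\Omega e_{\delta(j)}[g_j]$. As $e_\delta$ is increasing in $\delta$, we have $m_j\le(1-\frac\lambda4)^jm_0$. Because $\delta(j)$ decays only polynomially, it follows that
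\[
\sum_j\|\nabla w_j\|_{L^2}\le\sum_j\big(2\delta(j)^{-q}m_j\big)^{1/2}<\infty,\qquad\int_\Omega|E[g_j]|\le\delta(j)^{-2}m_j\to0 .
\]
Thus $g_j\to g$ in $H^1_\loc(M)$, and $\Ric[g_j]\to S(g)$ in $L^1(\Omega)$. On $M\setminus\Omega$ we have $\Ric[g_j]=\Ric[g_0]$, because $g_j-g_0$ has compact support in $\Omega$. Lemma \ref{lem:stab} now gives (ii) and (iii).

For general $\Omega$, take a locally finite cover of $M$ by relatively compact coordinate balls $U_1,U_2,\dots$ with boundaries of measure zero. The sets $\Omega_i:=(\Omega\cap U_i)\setminus\bigcup_{l<i}\overline{U_l}$ are open and disjoint, form a locally finite family, and cover $\Omega$ up to a null set. We carry out the construction in each $\Omega_i$ and add the perturbations.

The final assertion follows by taking $S=0$ and $\Omega=M$, since smooth Lorentzian metrics are dense among the continuous ones in the fine $C^0$-topology.
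\end{proof}

\begin{remark}
By (iii), the result does not depend on the way the vacuum equations are written. If $\Ric[g_j]\to0$ in $L^1_\loc$, then the same is true of the Einstein tensors, with indices in any position and with any density weight.
\end{remark}

We now construct the counterexample to the singularity theorems. On $\{t\ne0\}\subseteq\R\times\TT^{n-1}$ consider the Kasner metric
\[
g_K=-dt^2+\sum_{i=1}^{n-1}|t|^{2p_i}(dx^i)^2,\qquad(p_1,\dots,p_{n-1})=\big(-\tfrac27,\tfrac37,\tfrac67,0,\dots,0\big).
\]
It is a vacuum metric, since $\sum p_i=\sum p_i^2=1$. Its collapsing half $\{t<0\}$ ends in a curvature singularity at $t=0$.

\begin{Theorem}(Failure of the singularity theorems for $C^0\cap H^1$-metrics)\label{thm:main}

\noindent For every $n\ge4$ there is a $C^0\cap H^1$-metric $g$ on $M=\R\times\TT^{n-1}$, time-oriented by $\partial_t$ and equal to $g_K$ for $|t|\ge1$, which satisfies the following energy, causality, initial and genericity conditions.
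\begin{enumerate}
\item $\Ric[g]=0$ in distributions on $M$.
\item $(M,g)$ and its universal cover are globally hyperbolic, and the level sets of $t$ are Cauchy hypersurfaces.
\item The compact Cauchy hypersurface $\Sigma=\{t=-2\}$ has mean curvature $-\frac12$. Its lift to the universal cover is non-compact and contains a smooth future trapped sphere of dimension $n-2$.
\item Every inextendible causal curve that is a pregeodesic in $\{|t|>1\}$ satisfies the genericity condition at some point of $\{t>1\}$.
\end{enumerate}
Nevertheless:
\begin{enumerate}[resume]
\item $\sup_{x\in M}d_g(\Sigma,x)=\infty$.
\item Both ends of every curve as in (iv) have infinite affine length. In particular, every inextendible causal geodesic is complete, and every inextendible locally maximising timelike curve has infinite length to the future and to the past.
\item Almost every future directed unit timelike vector, and almost every future directed null vector, based at $\Sigma$ is the initial velocity of a causal geodesic $\R\to M$ that meets every level set of $t$.
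\end{enumerate}
Properties (i) and (iv)--(vii) also hold on the universal cover.
\end{Theorem}
\begin{proof}
Let $a(t)$ be smooth and positive with $a(t)=|t|$ for $|t|\ge\frac12$, and let
\[
g_0=-dt^2+\sum_ia(t)^{2p_i}(dx^i)^2,\qquad\Omega=\{|t|<1\}.
\]
Choose a constant $\epsilon_0>0$ so small that, over $\{|t|\le2\}$, every form within distance $\epsilon_0$ of $g_0$ is Lorentzian with $dt$ and $\partial_t$ timelike. Let $g$ be given by Theorem \ref{thm:dense} with $S=0$, where the numbers $\iota_j$ are chosen according to Lemma \ref{lem:flow}. Since $\Ric[g_0]=0$ outside $\Omega$, we obtain (i).

(ii) For $t$ in a bounded interval, future directed causal vectors satisfy $|X|\le C\,dt(X)$. So $t$ increases strictly along a future directed causal curve, and the curve has an endpoint at any end on which $t$ stays bounded. Hence each inextendible causal curve meets each level set of $t$ exactly once. The same holds on the cover. For continuous metrics, the existence of a Cauchy hypersurface implies global hyperbolicity \cite[Thm.\ 5.7]{Sae}.

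(iii) The hypersurface $\Sigma$ is flat and has principal curvatures $-p_i/2$, whose sum is $-\frac12$. Consider a round sphere of radius $\varrho$ in its lift, with outer unit normal $\nu$ expressed in the principal frame. Its two future null expansions are
\[
-\frac12\Big(1-\sum_ip_i\nu_i^2\Big)\pm\frac{n-2}\varrho\le-\frac1{14}+\frac{n-2}\varrho .
\]
So the sphere is trapped if $\varrho>14(n-2)$.

(v) The $t$-lines are timelike, which gives $d_g(\Sigma,(t,x))\ge t-1$ for $t\ge1$.

(vi) Let $c(s)$ be the part in $\{t>1\}$ of a curve as in (iv), parametrised affinely and future directed. By (ii), $t$ takes all values in $(1,\infty)$ along $c$. The momenta $P_i=g(\dot c,\partial_i)$ are constant, so
\[
\dot t^2=-g(\dot c,\dot c)+\sum_iP_i^2\,t^{-2p_i}\le C\,t^{4/7}.
\]
Hence $s$ grows at least like $t^{5/7}$, and in particular $s\to\infty$. The past end is treated by reflecting $t$. The remaining claims follow because locally maximising causal curves of a smooth metric are pregeodesics.

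(iv) With $c$ as above, choose a constant field $Y=Y^1\partial_1+Y^2\partial_2\ne0$ with $Y^1P_1+Y^2P_2=0$. It is a Killing field, hence a Jacobi field along $c$, and it is orthogonal to $\dot c$. Suppose that the tidal force operator vanished along all of $c$. Here the operator acts on $\dot c^\perp$, taken modulo $\dot c$ in the null case. Then the class of $Y$ would be an affine function of $s$ in a parallel orthonormal frame. So $g(Y,Y)$ would be constant or would grow like $s^2$, and hence at least like $t^{10/7}$. But
\[
g(Y,Y)=(Y^1)^2\,t^{-4/7}+(Y^2)^2\,t^{6/7}
\]
does neither. Thus the tidal force operator is non-zero at some point of $c$, which is the classical genericity condition. As the operator is symmetric and trace-free, it has a positive eigenvalue there. Since $g$ is smooth near that point, the distributional genericity condition of \cite[Sec.\ 2.3]{KOSS} holds as well.

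(vii) By Lemma \ref{lem:flow}, almost every such vector is the initial velocity of a causal geodesic that reaches $\{t=2\}$. We continue it in both directions as a Kasner geodesic. By (vi) it is then defined on $\R$.

Finally, curves and geodesics lift to the universal cover and project from it, which gives the last assertion.
\end{proof}

\begin{remark}\label{rem:meaning}
For Lipschitz metrics, (i)--(iii) imply $d_g(\Sigma,\cdot)\le2(n-1)$ by Hawking's theorem \cite{CGHKS}. By (v) this conclusion fails for $C^0\cap H^1$-metrics, and no notion of geodesic enters that statement.

Likewise, the universal cover satisfies the hypotheses of Penrose's theorem, and both $M$ and its cover satisfy those of the classical Hawking--Penrose theorem, apart from regularity. These theorems predict an inextendible causal geodesic with an end of finite affine length. By (vi) there is none, for any notion of geodesic that is the classical one where the metric is smooth. By (vii) this is not due to a shortage of geodesics. We do not claim that every local solution of the geodesic equation in $\{|t|\le1\}$, where the equation is only defined almost everywhere, can be continued as a solution. Nor do we claim the non-branching property that is assumed in \cite{KOSS}.
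\end{remark}

Other choices of $g_0$ and $S$ show that the timelike Bonnet--Myers theorem, which holds for Lipschitz metrics \cite{BS}, and uniqueness for the Cauchy problem fail as well.

\begin{Corollary}\label{cor:further}
Let $n\ge4$ and let $\eta$ be the Minkowski metric on $\R^n$.
\begin{enumerate}
\item For every $K>0$ there is a globally hyperbolic $C^0\cap H^1$-metric $g$ on $\R^n$ with $\Ric[g]=-Kg$ and $\sup d_g=\infty$.
\item There is a globally hyperbolic vacuum $C^0\cap H^1$-metric on $\R^n$ that equals $\eta$ outside a compact set and is smooth and non-flat on some open set.
\end{enumerate}
\end{Corollary}
\begin{proof}
As in the proof of Theorem \ref{thm:main}, a continuous metric that is uniformly close enough to $\eta$ is globally hyperbolic, and its $t$-lines are timelike of infinite length. For (i), apply Theorem \ref{thm:dense} with $g_0=\eta$, $\Omega=\R^n$ and $S(g)=-Kg$.

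For (ii), let $\bar g$ be a piece of $g_K$ in coordinates centred at $0$ with $\bar g(0)=\eta$. Let $\chi$ be a cut-off function supported in the open unit ball and equal to $1$ for $|x|\le\frac12$. For small $\varrho>0$ the metric $g_0=\eta+\chi(\cdot/\varrho)(\bar g-\eta)$ is uniformly close to $\eta$. Apply Theorem \ref{thm:dense} with $S=0$ and $\Omega=\{\varrho/4<|x|<\varrho\}$.
\end{proof}

\appendix

\section{Appendix: Geodesics across the bounce}\label{app:geod}

We keep the notation of the proofs of Theorems \ref{thm:dense} and \ref{thm:main}. Thus $g_{j+1}=g_j+w_j$ are smooth metrics on $\R\times\TT^{n-1}$ converging to $g$, and $\int(|w_j|+|\nabla w_j|)\le\iota_j$. The following is a stability argument based on Liouville's theorem.

\begin{Lemma}\label{lem:flow}
The numbers $\iota_j$ can be chosen so that, for $m\in\{0,1\}$, almost every future directed vector $X$ based at $\Sigma$ with $g(X,X)=-m^2$ is the initial velocity of a causal $g$-geodesic that reaches $\{t=2\}$.
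\end{Lemma}
\begin{proof}
Let $I=[-2,2]$. Let $\mathcal P$ be $T^*\TT^{n-1}$, with the zero section removed if $m=0$. The level sets of $t$ are spacelike. So the future directed vectors $X$ at time $t$ with $g_j(X,X)=-m^2$ are parametrised by $(x,P)\in\mathcal P$ via $P_i=g_j(X,\partial_i)$, and $X$ is a smooth function of $g_j(t,x)$ and $P$. With $t$ as the parameter, the geodesic equation of $g_j$ becomes the Hamiltonian system on $\mathcal P$ with Hamiltonian $-g_j(X,\partial_t)$. Let $Y_j$ be its vector field and $\Psi_j(t,\cdot)$ its flow from time $-2$. The flow preserves the Liouville measure. It exists for all $t\in I$, since $g_j$ is smooth and the level sets of $t$ are Cauchy hypersurfaces for $g_j$.

\medskip\noindent\emph{Convergence of the flows.} Fix a complete Riemannian distance $d$ on $\mathcal P$ and an exhaustion of $\mathcal P$ by compact sets $Z_j$. Suppose that $g_j$ has been constructed, and let $K_j$ be the closed $1$-neighbourhood of $\Psi_j(I\times Z_j)$. Below, $C_j$ denotes constants that depend on $g_j$ and $Z_j$ but not on $w_j$. On $I\times K_j$ we have $|Y_{j+1}-Y_j|\le C_j(|w_j|+|\nabla w_j|)$. Put
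\[
\Delta_j(z):=\min\Big\{1,\ \sup_{t\in I}d\big(\Psi_{j+1}(t,z),\Psi_j(t,z)\big)\Big\}.
\]
We apply Gronwall's inequality for the smooth field $Y_j$, up to the first time at which the distance reaches $1$. For $z\in Z_j$ this gives
\[
\Delta_j(z)\le C_j\int_I\big(1_{K_j}(|w_j|+|\nabla w_j|)\big)\big(t,\Psi_{j+1}(t,z)\big)\,dt .
\]
Since $\Psi_{j+1}(t,\cdot)$ preserves measure, $\int_{Z_j}\Delta_j\le C_j\iota_j$. We choose $\iota_j$ so that this is at most $2^{-j}$ for both values of $m$. Then $\sum_j\Delta_j(z)<\infty$ for almost every $z$, and for such $z$ the curves $\Psi_j(\cdot,z)$ converge uniformly in $\mathcal P$.

\medskip\noindent\emph{The limit equation.} For such $z$, let $c_j(t)$ and $X_j(t)$ be the position and the affine velocity of the corresponding $g_j$-geodesic at time $t$. They converge uniformly to continuous limits $c(t)$ and $X(t)$, with $g(X,X)=-m^2$ and $X^0:=dt(X)>0$. They satisfy
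\begin{equation}\label{eq:geod}
\frac{dc_j}{dt}=\frac{X_j}{X_j^0},\qquad\frac{dX_j}{dt}=-\frac{\Gamma[g_j](c_j)(X_j,X_j)}{X_j^0}.
\end{equation}
For compact $K\subseteq\mathcal P$ let $Z^K$ be the set of those $z$ for which the curves $\Psi_j(\cdot,z)$ converge uniformly and all stay in $K$. Countably many of these sets cover $\mathcal P$ up to a null set. By measure preservation,
\[
\int_{Z^K}\int_If(c_j(t))\,dt\,dz\le C_K\int_{I\times\TT^{n-1}}f
\]
for all Borel functions $f\ge0$, with $C_K$ independent of $j$. The same inequality holds for $c$, first for continuous $f$ by passing to the limit, and then for all Borel $f\ge0$.

We know that $\Gamma[g_j]\to\Gamma[g]$ in $L^1(I\times\TT^{n-1})$. Approximating $\Gamma[g]$ in $L^1$ by continuous functions and using these inequalities, we obtain $\Gamma[g_j]\circ c_j\to\Gamma[g]\circ c$ in $L^1(Z^K\times I)$. Along a subsequence, the convergence holds in $L^1(I)$ for almost every $z\in Z^K$. For these $z$ we pass to the limit in the integrated form of \eqref{eq:geod}. In the parameter $s=\int dt/X^0$, the curve $c$ is then a causal $g$-geodesic from $\Sigma$ to $\{t=2\}$. It has the prescribed initial velocity because all $g_j$ agree with $g$ near $\Sigma$.
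\end{proof}

\end{document}
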